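\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Bernoulli Reeb flows]{Every contact three-manifold carries Bernoulli Reeb flows with arbitrary Lyapunov exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every cooriented contact structure on a closed connected three-manifold is the kernel of a $C^\infty$ contact form whose Reeb flow is Bernoulli and has non-zero Lyapunov exponents. The form can be chosen to have unit volume and any prescribed positive exponent. We also show that every connected component of the group of area preserving diffeomorphisms of a compact surface contains a Bernoulli diffeomorphism with any prescribed positive exponent. This proves the strong flexibility conjecture of Bochi, Katok and Rodriguez Hertz in dimension two for all non-zero spectra.
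\end{abstract}
\maketitle

\section{Introduction}

The \emph{smooth realization problem} asks which ergodic properties a smooth conservative system can have on a given manifold. For the Bernoulli property the manifold presents no obstacle. Katok \cite{K79} constructed an area preserving $C^\infty$ Bernoulli diffeomorphism with non-zero Lyapunov exponents on every surface. Dolgopyat and Pesin \cite{DP} did the same in all higher dimensions, and Hu, Pesin and Talitskaya \cite{HPT} treated flows in dimension at least three. Later Pesin, Senti and Shahidi \cite{PSS} showed that on a surface one can also have polynomial decay of correlations, in the class $C^{1+\beta}$. These works go back to one device of Katok. Trajectories of a linear hyperbolic map are slowed down near finitely many points, and a radial change of coordinates turns the new invariant density into a smooth area.

The diffeomorphisms obtained in this way are isotopic to the identity, and the flows have fixed points. One is led to ask what can be realized when more than the manifold is prescribed. We consider two such questions.

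In the first one prescribes the isotopy class and the exponents. The \emph{strong flexibility conjecture} of Bochi, Katok and Rodriguez Hertz \cite[Conjecture 1.2]{BKRH} states that every list of numbers with zero sum is the Lyapunov spectrum of an ergodic map in every connected component of the group of volume preserving $C^\infty$ diffeomorphisms. Carrasco and Saghin \cite[Question 2]{CS} single out the case of non-zero exponents on tori. In a hyperbolic class of the $2$-torus, all positive exponents up to that of the linear map are realized by Anosov diffeomorphisms \cite{BKRH}. Gerber and Katok \cite{GK} found a Bernoulli diffeomorphism in every pseudo-Anosov class, without prescribing its exponent. We prove the conjecture for all surfaces, all components and all non-zero spectra.

In the second question one prescribes a contact structure and looks for an ergodic Reeb flow. Examples are known on special contact three-manifolds. They include contact Anosov flows (see \cite{FH}), the Bernoulli geodesic flows of Donnay \cite{Don} and of Burns and Gerber \cite{BG}, and zero entropy flows on the three-sphere \cite{K73,AGZ}. On an arbitrary contact manifold, Abbondandolo, Alves, Sa\u glam and Schlenk \cite{AASS} showed that the \emph{topological} entropy of a Reeb flow of unit volume can take any positive value. To our knowledge, it was not known whether every contact three-manifold has an ergodic Reeb flow. We show that it has a Bernoulli one, whose metric entropy at unit volume is any given positive number.

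Our proof uses the slow down of \cite{K79,PSS}, in the pseudo-Anosov form of \cite{GK}, as a way of \emph{adding area}. It places any desired amount of area at a periodic point and keeps the invariant cones. As the added area grows, the exponent tends continuously to zero; a slow down was used to lower entropy in \cite{HJJ}. Since every isotopy class contains maps of large dilatation that are pseudo-Anosov relative to a finite set, this answers the first question.

For the second we construct a return map on a page of an open book. Reeb flows modeled on a pseudo-Anosov monodromy were studied by Colin and Honda \cite{CH}, for other purposes. We have to arrange three things.

First, the return map must be exact, whereas a pseudo-Anosov map may have non-zero flux \cite{CHL}. We cancel the flux by adding area at fixed points that travel around the handles of the page.

Second, the return time must be positive, and its boundary value is dictated by the open book. The usual remedy \cite{TW} inserts an integrable region near the binding, which destroys ergodicity. Instead we twist along a flat cylinder parallel to the boundary. This raises the return time everywhere and respects the cones.

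Third, the exponent must be large compared with the volume. For this we link that twist with a second one, as in \cite{BE}, and iterate $N$ times. The exponent of the return map and the volume are then both of order $N$, so at unit volume the exponent of the flow is of order $\sqrt N$.

Section 2 collects definitions and known results, and Section 3 states the theorems. In Sections 4 and 5 we construct the slow down map and study its exponent. Section 6 proves the theorem on surfaces. Sections 7 through 9 prove the theorem on Reeb flows.

\section{Definitions and notations}

\subsection{Lyapunov exponents}
An ergodic area preserving surface diffeomorphism $f$ has exponents $\pm\lambda(f)$, where $\lambda(f)\ge0$. An ergodic volume preserving flow in dimension three without fixed points has exponents $\lambda,0,-\lambda$. In both cases $\lambda$ equals the metric entropy, by Pesin's formula.

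Two measurably cohomologous cocycles, each bounded together with its inverse, have the same exponents. So we may compute $\lambda$ in any measurable metric in which the derivative and its inverse are bounded.

\subsection{Cones}
A \emph{cone} in a plane is a set $\{v_1e_1+v_2e_2: v_1v_2\ge0\}$, where $(e_1,e_2)$ is a basis. We take a basis of area one and set $Q(v)=v_1v_2$. This form depends only on the cone and the area. An area preserving linear map $L$ that takes one cone into another has, up to sign, a matrix with non-negative entries $l_{ij}$. Hence
\begin{equation}\label{eq:Q}
Q(Lv)\ge(l_{11}l_{22}+l_{12}l_{21})\,Q(v)\ge Q(v)\quad\text{for $v$ in the cone.}
\end{equation}
We say that the inclusion is \emph{strict} if non-zero vectors of the first cone go to the interior of the second. In this case the form $Q\circ L-Q$ is positive definite (see \cite{Woj}). A continuous strictly invariant field of cones therefore gives a continuous strict infinitesimal Lyapunov function, and the results of Katok and Burns apply.

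\begin{prop}[\cite{KB}]\label{KB}
\begin{enumerate}
\item Let $f$ be a $C^\infty$ diffeomorphism of a closed surface preserving an area form. Let $U$ be a connected invariant open set with a continuous strictly invariant field of cones. Then $f|U$ is Bernoulli and has non-zero Lyapunov exponents.
\item An ergodic Reeb flow on a closed three-manifold with $\lambda>0$ is Bernoulli.
\end{enumerate}
\end{prop}

Factors and roots of Bernoulli maps are Bernoulli \cite{Orn}. Passing to the orientation cover of $U$ or to $f^2$, we see that Statement 1 needs no assumptions on orientation.

\subsection{Pseudo-Anosov maps}
Let $S$ be a closed connected surface and $P\subset S$ a finite set. A homeomorphism $F$ of $(S,P)$ is \emph{pseudo-Anosov} with dilatation $\Lambda>1$ if there are a finite invariant set $Z\supset P$ and a flat metric on $S\setminus Z$ with the following properties. The metric has charts $(x,y)$ with transition maps $(\pm x+c,\pm y+c')$. In these charts $DF=\operatorname{diag}(\pm\Lambda,\pm\Lambda^{-1})$. Each $z\in Z$ is a cone point of angle $p_z\pi$, where $p_z\in\mathbb N$, and $p_z=1$ only if $z\in P$.

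We write $\F^+(F)$ and $\F^-(F)$ for the expanding and contracting measured foliations, or for their projective classes, and $i(\cdot,\cdot)$ for the intersection number. We use the following facts; see \cite{Th,FM,Iv}, and \cite{Wu} for non-orientable surfaces.
\begin{enumerate}
\item[(P1)] A mapping class of $(S,P)$ that has infinite order and preserves no essential multicurve has a pseudo-Anosov representative. Such classes exist if $P$ has at least five points.
\item[(P2)] Let $S$ be orientable. In the space of projective measured foliations, $F^n\to\F^+(F)$ uniformly on compact sets that miss $\F^-(F)$. A foliation of a pseudo-Anosov map has positive intersection number with every foliation not proportional to it. It is not fixed by any non-trivial product of twists about disjoint curves.
\item[(P3)] Let $S$ be orientable. A marked flat structure, that is, a quadratic differential with at most simple poles in $P$, is determined by its horizontal and vertical foliations and depends continuously on them \cite{GM}.
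\end{enumerate}

\subsection{Reeb flows and open books}
A \emph{contact form} on a closed three-manifold $Y$ is a $1$-form $\alpha$ such that $\alpha\wedge d\alpha$ vanishes nowhere. Its \emph{volume} is $\int\alpha\wedge d\alpha$. Its \emph{Reeb field} $\mathcal R$ is defined by $\alpha(\mathcal R)=1$ and $\iota_{\mathcal R}d\alpha=0$, and it preserves $\alpha\wedge d\alpha$.

An open book \emph{supports} a contact structure if, for some defining form, $\mathcal R$ is positively transverse to the interiors of the pages and positively tangent to the binding. The \emph{monodromy} is the return map to a page of a flow that is positively transverse to the pages and runs along meridians near the binding.

\begin{prop}[\cite{Gir}, see also \cite{Et}]\label{Giroux}
Every cooriented contact structure on a closed connected three-manifold is supported by an open book with connected binding. Two contact manifolds are contactomorphic if they are supported by open books with the same page and with monodromies isotopic relative to the boundary.
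\end{prop}

\section{Main Results}

\begin{thm}\label{reeb}
Let $\xi$ be a cooriented contact structure on a closed connected three-manifold. For any $\lambda>0$ there is a $C^\infty$ contact form $\alpha$ satisfying:
\begin{enumerate}
\item $\ker\alpha=\xi$ and $\int\alpha\wedge d\alpha=1$;
\item the Reeb flow of $\alpha$ is Bernoulli with respect to $\alpha\wedge d\alpha$;
\item its Lyapunov exponents are $\lambda,0,-\lambda$.
\end{enumerate}
\end{thm}

\begin{thm}\label{surface}
Let $M$ be a compact connected surface, orientable or not, with or without boundary, and let $m$ be a smooth area on $M$. Let $\mathcal C$ be a connected component of the group of $m$-preserving $C^\infty$ diffeomorphisms. For any $\lambda>0$ there is a Bernoulli diffeomorphism $f\in\mathcal C$ with Lyapunov exponents $\lambda,-\lambda$.
\end{thm}

In dimension two, Theorem \ref{surface} leaves only the spectrum $(0,0)$ of the conjecture in \cite{BKRH}. Our method does not reach that spectrum, and it does not apply to the conjecture in higher dimensions.

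Every homotopy class of cooriented plane fields on a closed oriented three-manifold contains a contact structure (see \cite{Gei}). Every Reeb field equals its own curl for some Riemannian metric whose volume it preserves \cite{EG}. Hence Theorem \ref{reeb} has the following consequence.

\begin{cor}
On a closed connected oriented three-manifold, every homotopy class of nowhere vanishing vector fields contains a field that generates a Bernoulli flow and is a steady solution of the Euler equations for some Riemannian metric.
\end{cor}

\section{A slow down of a pseudo-Anosov map}

\subsection{The definition of the slow down map}
Let $F$ be a pseudo-Anosov map of $(S,P)$ and let $m_0$ be the flat area. Near $z\in Z$ write $(x,y)=\sqrt u\,(\cos\vartheta,\sin\vartheta)$ with $\vartheta\in\R/p_z\pi\Z$. In these coordinates $F$ is the time-$1$ map of the vector field
$$
X_0=(x\partial_x-y\partial_y)\log\Lambda,
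$$
followed by an isometry $R$ onto a neighborhood of $F(z)$. This isometry has the form $(u,\vartheta)\mapsto(u,\pm\vartheta+k\pi)$.

Choose $u_0>0$ and set
$$
B_z=\{u\le2\Lambda^2u_0\},\qquad B'_z=\{u\le4\Lambda^4u_0\}.
$$
We take $u_0$ so small that the disks $B'_z$ are embedded and pairwise disjoint. Fix a smooth non-increasing function $\rho\ge0$ on $(0,\infty)$ such that $\rho(u)=0$ for $u\ge u_0$ and $\rho(u)=1/(u\log^2u)$ for small $u$. Note that $\rho$ is integrable.

Let $t=(t_z)_{z\in Z}$ be positive numbers, constant along the orbits of $F$. We call them \emph{weights}. In $B'_z$ set
$$
\psi(u)=\frac1{1+t_z\rho(u)},\qquad X=\psi(u)X_0,
$$
and let $\psi=1$ outside these disks. Denote by $g^s$ the local flow of $X$, and define
$$
G_t=\begin{cases}R\circ g^1&\text{in each }B_z,\\ F&\text{elsewhere.}\end{cases}
$$
In unit time the flow changes $u$ by a factor of at most $\Lambda^2$, so the two formulas agree near $\partial B_z$. Thus $G_t$ is a homeomorphism of $S$, is smooth off $Z$, and is isotopic to $F$ relative to $Z$. It preserves the measure $\nu_t=m_0/\psi$, whose total mass is
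\begin{equation}\label{eq:area}
A_t=m_0(S)+\sum_{z\in Z}c_zt_z,\qquad c_z=\frac{p_z\pi}2\int_0^\infty\rho\,du>0.
\end{equation}

\subsection{Smoothness}
In $B'_z$ we use the coordinates
$$
w=\frac{p_z\pi}2\int_0^u\frac{du'}{\psi(u')},\qquad\theta=\pm\frac{\vartheta}{p_z\pi}\in\R/\Z.
$$
The number $w$ is the $\nu_t$-area enclosed by the circle $u=\text{const}$, and $\nu_t$ is given by the form $d\theta\wedge dw$.

Fix an $F$-invariant set $P_0\subset P$, possibly empty. At a point of $Z\setminus P_0$ we declare $\sqrt w\,e^{2\pi i\theta}$ to be a smooth chart. We replace each point of $P_0$ by the circle $w=0$ and use $(w,\theta)$ as a smooth collar. This gives a compact smooth surface $M_t$, on which $\nu_t$ is a smooth positive area.

\begin{prop}\label{smooth}
The map $G_t$ is a $C^\infty$ diffeomorphism of $M_t$. In each $B'_z$ we have $\iota_X(d\theta\wedge dw)=dH$, where $H=\pm\frac12u\sin2\vartheta\,\log\Lambda$, and $H$ vanishes to infinite order at $w=0$.
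\end{prop}
\begin{proof}
The contraction of $X$ with $\nu_t$ equals that of $X_0$ with $m_0$, which is $\pm d(xy)\log\Lambda$. Set $v=1/|\log u|$. For small $u$,
$$
w=\frac{p_z\pi}{2}\bigl(t_zv+e^{-1/v}\bigr).
$$
The right-hand side is smooth for $v\ge0$ and has positive derivative at $0$. Hence $v$ is a smooth function of $w\ge0$, and $u=e^{-1/v}$ vanishes to infinite order at $w=0$. It follows that $H$ and $X$ are smooth in the new charts. In these charts $R$ is a rotation or a reflection.
\end{proof}

\subsection{Invariant cones}
Let $K_0$ be the cone $\{|dy|\le|dx|\}$. The next computation is Katok's \cite{K79}.

\begin{lem}\label{cones}
At every point of $B_z\setminus\{z\}$ the derivative $DG_t$ maps $K_0$ strictly into $K_0$.
\end{lem}
\begin{proof}
By the variational equations of $X$, the slope $k$ of a tangent vector satisfies
$$
\dot k=-2\bigl(\psi k+\psi'(u)\,(x+ky)(y+kx)\bigr)\log\Lambda .
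$$
Since $\psi>0$ and $\psi'\ge0$, we have $\dot k<0$ at $k=1$ and $\dot k>0$ at $k=-1$. The isometry $R$ preserves $K_0$.
\end{proof}

\section{The Lyapunov exponent of the slow down map}

We shall compose $G_t$ with a further map $T$. Call a pair $(T,\K)$ \emph{admissible} if:
\begin{enumerate}
\item[(A1)] $\K$ is a continuous field of cones on $S\setminus Z$, equal to $K_0$ on the disks $B'_z$, and $DF$ maps $\K$ strictly into itself at every point outside the disks $B_z$;
\item[(A2)] $T$ is an $m_0$-preserving diffeomorphism of $S\setminus Z$, equal to the identity on the disks $B'_z$, and $DT$ maps $\K$ into itself.
\end{enumerate}
For example, $(\mathrm{Id},K_0)$ is admissible. Below, $Q$ is the form associated with $\K$ and the area $\nu_t$.

\begin{prop}\label{exponent}
Let $(T,\K)$ be admissible and $f_t=G_t\circ T$. Then:
\begin{enumerate}
\item $f_t$ is a Bernoulli $C^\infty$ diffeomorphism of $(M_t,\nu_t/A_t)$, and $\lambda(f_t)>0$;
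\item $\lambda(f_t)$ depends continuously on the weights;
\item $A_t\lambda(f_t)\le C\log(2+\max_zt_z)$, where $C$ does not depend on the weights;
\item if $\kappa\ge1$ is a measurable function and $Q(Df_tv)\ge\kappa\,Q(v)$ for all $v\in\K$, then $A_t\lambda(f_t)\ge\frac12\int\log\kappa\,d\nu_t$.
\end{enumerate}
\end{prop}
\begin{proof}
Cap the boundary circles of $M_t$ with disks, and extend $f_t$ to the caps by the corresponding rotations and reflections. The extension is smooth by Proposition \ref{smooth}. By Lemma \ref{cones}, (A1) and (A2), the field $\K$ is strictly invariant on the connected set $S\setminus Z$. Statement 1 now follows from Proposition \ref{KB}.

From here on, norms are taken in the flat metric. We have
$$
\|DX\|\le(\psi+2u\psi')\log\Lambda .
$$
Since $u|\rho'|\le\rho$ for small $u$, this is bounded, locally uniformly in the weights. So are $\|Df_t^{\pm1}\|$, and we may compute exponents in the flat metric.

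To prove Statement 2, denote by $\ell_n(q)$ the minimum of $|Df_t^nv|$ over unit vectors $v\in\K(q)$, and set
$$
a_n(t)=\frac1{A_t}\int\log\|Df_t^n\|\,d\nu_t,\qquad b_n(t)=\frac1{A_t}\int\log\ell_n\,d\nu_t.
$$
Both functions are continuous, by dominated convergence. The sequence $a_n$ is subadditive, and $b_n$ is superadditive because $\K$ is invariant.

For a non-zero $v\in\K(q)$, \eqref{eq:Q} gives $Q(Df_t^nv)\ge Q(Df_tv)>0$ for all $n\ge1$. Almost every orbit returns infinitely often to some compact subset of $S\setminus Z$, on which $Q(v)\le C|v|^2$. Hence the stable direction at almost every $q$ lies outside the closed cone $\K(q)$. It follows that $\frac1n\log\ell_n\to\lambda(f_t)$ almost everywhere, and
$$
\inf_n\frac{a_n(t)}n=\lambda(f_t)=\sup_n\frac{b_n(t)}n.
$$
Thus $\lambda(f_t)$ is both upper and lower semicontinuous.

For Statement 3 we use $\lambda(f_t)\le a_1(t)$. The map $T$ and the complement of the disks contribute to $A_ta_1(t)$ an amount bounded independently of the weights. In $B_z$ we have $\log\|DG_t\|\le\int_0^1\|DX\|\circ g^s\,ds$. Since $g^s$ preserves $\nu_t$, the contribution of $B_z$ is at most
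$$
\int_{B'_z}\|DX\|\,d\nu_t\le C+C\int_0^{u_0}\frac{u\psi'}{\psi}\,du
=C+C\int_0^{u_0}\log(1+t_z\rho)\,du .
$$
Here we integrated by parts. The last expression is at most $C'\log(2+t_z)$.

Finally, under the assumption of Statement 4,
$$
Q(Df_t^nv)\ge Q(v)\prod_{j<n}\kappa(f_t^jq)\quad\text{for }v\in\K(q).
$$
Take $v$ with $Q(v)>0$, let $n$ run over the returns to a compact subset of $S\setminus Z$, and apply the ergodic theorem.
\end{proof}

\section{Proof of Theorem \ref{surface}}

\subsection{Pseudo-Anosov maps of large dilatation}
The following lemma is a standard ping-pong argument (compare \cite{Pap,Iv}). If $S$ is not orientable, all statements about foliations refer to the orientation cover.

\begin{lem}\label{pingpong}
Let $h_1,h_2,\phi$ be mapping classes of $(S,P)$, with $h_1$ and $h_2$ pseudo-Anosov. Assume that
$$
\phi\F^+(h_2)\ne\F^-(h_1),\qquad\F^+(h_1)\ne\F^-(h_2).
$$
Then $F_n=h_1^n\phi h_2^n$ is pseudo-Anosov for large $n$. Moreover, $\F^+(F_n)\to\F^+(h_1)$, $\F^-(F_n)\to\F^-(h_2)$, and the dilatation $\Lambda_n$ of $F_n$ tends to infinity.
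\end{lem}
\begin{proof}
If a class has finite order or preserves a multicurve, then so does its lift. By (P1) we may therefore assume that $S$ is orientable. Let $|\mu|$ be the length of a measured foliation $\mu$ in a fixed hyperbolic metric on $S\setminus P$.

Take small closed neighborhoods $U^+$ of $\F^+(h_1)$ and $U^-$ of $\F^-(h_2)$. By (P2) there is $c>0$ such that
\begin{equation}\label{eq:int}
i(\mu,\mu')\ge c\,|\mu|\,|\mu'|\qquad\text{for }\mu\in U^+,\ \mu'\in U^-.
\end{equation}
In particular, $U^+$ and $U^-$ are disjoint. Fix an essential curve $\gamma$ outside both.

By (P2), for large $n$ the class $F_n$ maps the complement of $U^-$ into $U^+$. Then $F_n^{-1}$ maps the complement of $U^+$ into $U^-$. So $F_n^{\pm j}\gamma\in U^\pm$ for $j\ge1$, and the curves $F_n^j\gamma$, $j\in\Z$, are all distinct. Hence $F_n$ has infinite order.

An invariant multicurve $\mu$ would lie in $U^+\cup U^-$, say in $U^+$. By \eqref{eq:int},
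$$
c\,|\mu|\,|F_n^{-j}\gamma|\le i(\mu,F_n^{-j}\gamma)=i(\mu,\gamma)\quad\text{for all }j\ge1.
$$
This is impossible, since only finitely many curves have bounded length. Thus $F_n$ is pseudo-Anosov. Its foliations are the limits of $F_n^{\pm j}\gamma$ and so lie in $U^\pm$. As $U^\pm$ can be taken arbitrarily small, the foliations converge as claimed.

Normalize $\mu'=\F^-(F_n)$ by $|\mu'|=1$. Then
$$
c\,|F_n\gamma|\le i(F_n\gamma,\mu')=\Lambda_n\,i(\gamma,\mu')\le C\Lambda_n.
$$
The curves $F_n\gamma$ converge projectively to $\F^+(h_1)$, which is not a curve. Hence their lengths tend to infinity, and so does $\Lambda_n$.
\end{proof}

\subsection{Tuning the exponent}
By Moser's argument \cite{Mos}, applied to families, the components of the group of $m$-preserving diffeomorphisms correspond to isotopy classes of diffeomorphisms. On a surface these are the same as isotopy classes of homeomorphisms.

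Collapse each boundary circle of $M$ to a point. We obtain a closed surface $S$ with a finite set $P_0$, and $\mathcal C$ becomes a mapping class of $(S,P_0)$. Choose a representative $\phi$ that fixes five further points, and add them to $P_0$ to form $P$.

Let $h$ be a pseudo-Anosov class of $(S,P)$ fixing $P$ pointwise. Let $D$ be a Dehn twist about the boundary of a disk that meets $P$ in exactly two points, both outside $P_0$. Set
$$
h_1=h,\qquad h_2=\phi^{-1}Dh^{-1}D^{-1}\phi .
$$
By (P2), $\phi\F^+(h_2)=D\F^-(h)\ne\F^-(h)$. Also $\F^-(h_2)=\phi^{-1}D\F^+(h)$ differs from $\F^+(h)$, after replacing $D$ by $D^2$ if necessary. So Lemma \ref{pingpong} applies to
$$
h_1^n\phi h_2^n=(h^nDh^{-n})D^{-1}\phi .
$$
Both $D$ and $h^nDh^{-n}$ are supported in disks that miss $P_0$, so this class equals $\phi$ relative to $P_0$. We obtain a pseudo-Anosov map $F$ isotopic to $\phi$ relative to $P_0$, with $\log\Lambda>2\lambda$.

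Slow $F$ down with all weights equal to a number $t>0$, and use the pair $(\mathrm{Id},K_0)$. Outside the disks $B_z$ we have $Q=\frac12(dx^2-dy^2)$, and so $Q(DFv)\ge\Lambda^2Q(v)$. By \eqref{eq:Q} and Statement 4 of Proposition \ref{exponent},
$$
\lambda(G_t)\ge\frac{m_0(S\setminus\bigcup_zB_z)}{A_t}\,\log\Lambda .
$$
This exceeds $\lambda$ if $u_0$ and $t$ are small. Fix such a $u_0$. By Statement 3 and \eqref{eq:area}, $\lambda(G_t)\to0$ as $t\to\infty$. By Statement 2, $\lambda(G_t)=\lambda$ for some $t$.

The natural identification of $M$ with $M_t$ is isotopic to a diffeomorphism. By Moser's theorem we may assume that this diffeomorphism takes $m$ to a multiple of $\nu_t$. It conjugates $G_t$ to a Bernoulli element of $\mathcal C$ with exponents $\pm\lambda$. \qed

\section{Proof of Theorem \ref{reeb}: an exact return map}

Take an open book with connected binding that supports $\xi$. Denote by $\Sigma$ its page, an oriented surface of genus $\mathsf g$, and by $\phi$ its monodromy. Let $S$ be obtained from $\Sigma$ by collapsing the boundary to a point $z_0$.

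\subsection{Marked points}
Choose interior points $z_1,\dots,z_k$ with $k=4\mathsf g+5$, and set $P=\{z_0,\dots,z_k\}$. After an isotopy, $\phi$ fixes each of them. For $1\le i\le k$ choose a closed $1$-form $\beta_i$ on $\Sigma\setminus\{z_i\}$ with integral $1$ around $z_i$. Such a form exists because $\Sigma$ has boundary.

Let $g$ be an orientation preserving homeomorphism of $S$ fixing $P$ pointwise. The class $g^*[\beta_i]-[\beta_i]$ vanishes on the loop around $z_i$, so it defines an element
$$
n_i(g)\in H^1(\Sigma;\R).
$$
This element depends only on the isotopy class of $g$ relative to $P$, and
$$
n_i(g\circ g')=g'^*n_i(g)+n_i(g').
$$
If $g$ is supported in a disk of $S$, then $n_i(g)=0$ and $g^*=\mathrm{Id}$, because $H_1(\Sigma)$ is generated by curves that miss the disk.

Pushing $z_i$ along a loop changes $n_i$ by the Poincar\'e dual of the loop, up to sign. It changes neither the other $n_j$ nor the isotopy class relative to $z_0$. We may thus move $4\mathsf g$ of the vectors $n_i(\phi)$ to within a bounded distance of arbitrarily large positive and negative multiples of the vectors of a basis. Therefore we may assume:
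\begin{equation}\label{eq:span}
\text{the non-negative combinations of the $n_i(\phi)$ fill $H^1(\Sigma;\R)$.}
\end{equation}

\subsection{Two cylinders}
A \emph{flat cylinder} is a closed annulus in $S\setminus Z$ filled by parallel closed geodesics. It has affine coordinates $(w,\theta)$ with $\theta\in\R/\Z$, in which the area form is $d\theta\wedge dw$. A \emph{twist} in it is a map
$$
(w,\theta)\mapsto(w,\theta+\chi(w)),
$$
extended by the identity. Here $\chi$ is smooth and monotone, equals $1$ near one end and $0$ near the other, and has non-zero derivative on the middle geodesic. We call the twist \emph{decreasing} or \emph{increasing} according to the behavior of $\chi$. These are the two possible directions of twisting, and they do not depend on the choice of coordinates.

\begin{lem}\label{cyl}
There is a pseudo-Anosov map $F$ of $(S,P)$, fixing $P$ pointwise and isotopic to $\phi$ relative to $z_0$, with $n_i(F)=n_i(\phi)$ for all $i$. It has flat cylinders $W_a,W_b$ with intersecting middle geodesics such that:
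\begin{enumerate}
\item $W_a$ surrounds a disk containing $z_0$, and $W_b$ surrounds a disk not containing $z_0$;
\item their slopes $k_a,k_b$ have opposite signs, and $\Lambda^{-1}<|k_a|,|k_b|<\Lambda$;
\item the cone $K_1$ spanned by $(1,k_a)$ and $(1,k_b)$ is mapped into itself by the derivative of any decreasing twist in $W_a$ and of any increasing twist in $W_b$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $a$ be a curve bounding a disk that meets $P$ in $\{z_0,z_1\}$. Let $b$ bound a disk that meets $P$ in $\{z_2,z_3\}$. Replacing $b$ by its image under a high power of a pseudo-Anosov class fixing $P$ pointwise, we may assume that $a$ and $b$ fill $S\setminus P$.

Let $h$ be the product of a decreasing Dehn twist about $a$ and an increasing one about $b$. We recall Thurston's construction \cite{Th}. There is a flat structure in which $a$ and $b$ are the cores of two orthogonal cylinders and both twists are affine. In a suitable basis $e_a,e_b$ along the cylinders, their derivatives are
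$$
\begin{pmatrix}1&l\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\l&1\end{pmatrix},\qquad l=i(a,b)>0.
$$
So $h$ is pseudo-Anosov. Its expanding direction is interior to the cone spanned by $e_a$ and $e_b$, and its contracting direction lies outside this cone. In the eigencoordinates of $h$ the two cylinders therefore have finite non-zero slopes of opposite signs, and Statement 3 holds for them.

If $\phi\F^+(h)=\F^-(h)$, compose $\phi$ on the right with the twist about $b$. By (P2) this destroys the equality, and it changes neither the $n_i$ nor the class relative to $z_0$. By Lemma \ref{pingpong}, $F_n=h^n\phi h^n$ is pseudo-Anosov for large $n$, its foliations converge to those of $h$, and $\Lambda_n\to\infty$. Both twists are supported in disks that either miss $z_0$ or can be rotated about it. Hence $F_n$ equals $\phi$ relative to $z_0$, and $n_i(F_n)=n_i(\phi)$.

Normalize the transverse measures so that they converge. By (P3), the flat structures of $F_n$ converge to that of $h$. The holonomy around a flat cylinder remains a translation under a small change of the flat structure. So the cylinder persists, slightly narrowed, and its slope changes little. We obtain cylinders homotopic to $a$ and $b$ in $S\setminus P$, and their middle geodesics intersect since $i(a,b)>0$. Statement 3 depends only on the signs of the slopes. Thus $F=F_n$ has the required properties for large $n$.
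\end{proof}

Fix $F$, a decreasing twist $D_a$ in $W_a$ and an increasing twist $D_b$ in $W_b$. Fix also closed curves $\gamma_1,\dots,\gamma_{2\mathsf g}$ in $S\setminus Z$ that generate $H_1(\Sigma)$. Choose $u_0$ so small that the disks $B'_z$ miss these curves and both cylinders.

Pick $L\in(1,\Lambda)$ with $L^{-1}\le|k_a|,|k_b|\le L$. Let $\K$ be a continuous field of cones around the $x$-axis that equals $K_0$ on the disks $B'_z$ and $K_1$ on $W_a\cup W_b$, and whose boundary slopes lie between $L^{-1}$ and $L$ in absolute value. The derivative $DF$ divides slopes by $\Lambda^2>L^2$, so (A1) holds. By Lemma \ref{cyl}, the pair $(T,\K)$ is admissible for every product $T$ of non-negative powers of $D_a$ and $D_b$.

\subsection{Cancelling the flux}
We slow $F$ down with $P_0=\{z_0\}$. The surface $M_t$ is then a copy of $\Sigma$. Denote by $\omega$ its area form.

\begin{lem}\label{flux}
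There are weights, with $t_{z_0}=1$, and a primitive $\beta$ of $\omega$ such that $G_t^*\beta-\beta$ is exact.
\end{lem}
\begin{proof}
For any primitive $\beta$ the form $G_t^*\beta-\beta$ is closed. Its class is determined by the numbers
$$
\int_{F(\gamma_j)}\beta-\int_{\gamma_j}\beta,\qquad1\le j\le2\mathsf g,
$$
and these involve only points where $\psi=1$.

Start with all weights equal to $1$. Choose a primitive $\beta^0$, and let $\mathfrak f$ be the resulting class. Now give $z_i$ the weight $1+s_i$, where $s_i\ge0$ and $1\le i\le k$. Consider the form
$$
\beta^0+\sum_{i=1}^ks_ic_{z_i}\beta_i .
$$
It is a primitive of the new area form outside the disks $\{u<u_0\}$. By the definition of $c_z$, its integral around each interior disk equals the new area of that disk. Hence it extends to a smooth primitive $\beta$ on $M_t$. The class of $G_t^*\beta-\beta$ is
$$
\mathfrak f+\sum_{i=1}^ks_ic_{z_i}n_i(F),
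$$
and by \eqref{eq:span} we can choose the $s_i$ to make it zero.
\end{proof}

From now on we fix the weights given by Lemma \ref{flux} at all points other than $z_0$. We let the weight at $z_0$ vary, denote it by $t\ge1$, and write $A=A_t$.

The closed geodesics of $W_a$ and the circles $u=\text{const}$ in $B'_{z_0}$ are parallel to the boundary. On both annuli let $w$ be the area between the circle and the boundary, and orient $\theta$ so that $\omega=d\theta\wedge dw$. By Stokes' theorem, $\beta$ has integral $A-w$ along each of these circles. Adding an exact form, we may assume that
\begin{equation}\label{eq:beta}
\beta=(A-w)\,d\theta\qquad\text{on }B'_{z_0}\text{ and on }W_a.
\end{equation}
The function $A-w$ does not depend on $t$ outside the disk $\{u<u_0\}$ around $z_0$. So we can keep $\beta$ fixed outside this disk as $t$ varies, and define it by \eqref{eq:beta} inside. The form $G_t^*\beta-\beta$ then remains exact for all $t$.

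\section{Proof of Theorem \ref{reeb}: a lower bound for the return time}

For positive integers $j$ and $N$ set
$$
T=D_b\circ D_a^j,\qquad f=G_t\circ T^N .
$$
By Proposition \ref{exponent}, $f$ is Bernoulli.

\subsection{The rotation of the boundary}
For $\Theta\in\R$ let $U_\Theta(w,\theta)=(w,\theta+\Theta\chi(w))$, where $\chi(0)=1$ and $\chi$ vanishes outside a thin collar. The map $G_t$ rotates the boundary rigidly and is isotopic to $\phi$ as a map of $(S,z_0)$. The kernel of the homomorphism from the mapping class group of $(\Sigma,\partial\Sigma)$ to that of $(S,z_0)$ is generated by $U_1$ (see \cite{FM}). Hence there is $\Theta_0$ such that $G_t\circ U_{-\Theta_0}$ fixes the boundary and is isotopic to $\phi$ relative to it. By continuity, one number $\Theta_0$ serves for all $t$.

Relative to the boundary, $D_b$ is isotopic to the identity and $D_a$ is isotopic to $U_1$. Therefore, for $\Theta=\Theta_0+Nj$,
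\begin{equation}\label{eq:mono}
f\circ U_{-\Theta}\ \text{ is isotopic to $\phi$ relative to the boundary.}
\end{equation}

\subsection{The return time}
Suppose that a map $g$ rotates the boundary rigidly and that $g^*\beta-\beta$ is exact. Denote by $\sigma_g$ the primitive of this form that vanishes on the boundary. We have
\begin{equation}\label{eq:cocycle}
\sigma_{g\circ g'}=\sigma_g\circ g'+\sigma_{g'}.
\end{equation}
Let $w_a$ be the area between $W_a$ and the boundary.

\begin{lem}\label{actions}
The functions $\sigma_{G_t}$, $\sigma_{D_b}$ and $\sigma_{D_a}$ are defined, and there is $C$ such that for all $t\ge1$,
$$
|\sigma_{G_t}|\le C,\qquad|\sigma_{D_b}|\le C,\qquad-(A-w_a)\le\sigma_{D_a}\le0 .
$$
\end{lem}
\begin{proof}
In $B_{z_0}$ the rotation $R$ preserves $\beta$. By Cartan's formula,
\begin{equation}\label{eq:sigma}
\sigma_{G_t}=\int_0^1\bigl(\beta(X)+H\bigr)\circ g^s\,ds\qquad\text{in }B_{z_0}.
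\end{equation}
The function $H$ is bounded independently of $t$, and $|\beta(X)|\le C(A-w)\psi$. Since $\rho$ is non-increasing,
$$
A-w\le C+Ct\int_u^\infty\rho\,du'\le C'\bigl(1+t\rho(u)\bigr)=\frac{C'}{\psi}.
$$
So \eqref{eq:sigma} is bounded independently of $t$. Near $\partial B_{z_0}$ it does not depend on $t$ at all. Outside $B_{z_0}$ neither $G_t$ nor $G_t^*\beta-\beta$ depends on $t$, and hence neither does $\sigma_{G_t}$.

The closed form $D_b^*\beta-\beta$ is supported in a disk that misses $B'_{z_0}$. It has a primitive supported in that disk and independent of $t$.

Finally, \eqref{eq:beta} gives $D_a^*\beta-\beta=(A-w)\chi'(w)\,dw$ on $W_a$, and this form vanishes elsewhere. Here $w_a\le w\le A$, $\chi'\le0$ and $\int\chi'\,dw=-1$. The last estimate follows.
\end{proof}

Define the \emph{return time}
$$
\tau=\Theta A+\sigma_f .
$$
The constant $\Theta A$ is not ours to choose. As we shall see in Section 9, it is the value that lets the contact form extend across the binding.

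\begin{lem}\label{positive}
There is $j$ such that $\tau\ge NA$ for all $N\ge1$ and $t\ge1$. For this $j$ and for $t=1$ we have $\tau\le CN$, where $C$ does not depend on $N$.
\end{lem}
\begin{proof}
By \eqref{eq:cocycle},
$$
\tau=\Theta_0A+\sigma_{G_t}\circ T^N+\sum_{i=0}^{N-1}(jA+\sigma_T)\circ T^i,
\qquad\sigma_T=\sigma_{D_b}\circ D_a^j+j\sigma_{D_a}.
$$
Lemma \ref{actions} yields
$$
\tau\ge-|\Theta_0|A-C+N(jw_a-C).
$$
The difference $A-w_a$ does not depend on $t$, and $w_a$ is positive and increases with $t$. Hence $w_a\ge cA$ for some $c>0$ and all $t\ge1$. Also $A\ge m_0(S)$. So $\tau\ge NA$ once $j$ is large. The upper bound follows from the same formula.
\end{proof}

We fix this $j$. Note that $\Theta>0$, since $\tau=\Theta A$ on the boundary.

\section{Completion of the proof of Theorem \ref{reeb}}

\subsection{The contact form}
Let $Y_0$ be the quotient of $M_t\times\R$ by the map
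$$
(q,s)\mapsto(f(q),s-\tau(q)).
$$
Since $\tau>0$, this is a compact manifold, and its boundary is a torus. Since $d\tau=f^*\beta-\beta$, the contact form $\alpha=ds+\beta$ descends to $Y_0$. Its Reeb field is $\partial_s$. So the Reeb flow is the special flow over $f$ with roof function $\tau$, and the volume is
$$
V=\int\tau\,\omega .
$$
We close up $Y_0$ by collapsing circles in its boundary. For the case of a disk this is done in \cite{AGZ}.

\begin{lem}\label{binding}
The form $\alpha$ defines a $C^\infty$ contact form on a closed manifold $Y$, which is the union of the interior of $Y_0$ and one closed Reeb orbit. The contact manifold $(Y,\ker\alpha)$ is contactomorphic to the given one.
\end{lem}
\begin{proof}
Near the boundary $T$ is the identity, and $f=R\circ g^1$, where $R$ is the rotation by $\Theta$ modulo $1$. On the product of a thin collar with $\R$ consider the form
$$
\alpha_1=(A-w)\,d\theta+(\Theta A+H)\,dr,\qquad r\in\R.
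$$
The function $H$ is $R$-invariant, so $\alpha_1$ descends to the quotient by the map $(w,\theta,r)\mapsto(w,\theta+\Theta,r-1)$. Near $w=0$ it is a contact form, and its Reeb field is a positive multiple of $\partial_r+X$. The return map to $\{r=0\}$ is therefore $R\circ g^1=f$. By \eqref{eq:sigma}, the return time is $\Theta A+\sigma_{G_t}=\tau$.

Both $\alpha$ and $\alpha_1$ restrict to $\beta$ on the section. Extending the identity of the section along the Reeb flows, we obtain a diffeomorphism between neighborhoods of the two boundary tori that takes $\alpha$ to $\alpha_1$.

The functions $r$ and $\theta'=\theta+\Theta r$ are coordinates modulo $1$ on the quotient. In these coordinates
$$
\alpha_1=(A-w)\,d\theta'+(\Theta w+H)\,dr .
$$
Collapse the circles $\{w=0,\ \theta'=\text{const}\}$, and use $\zeta=\sqrt w\,e^{2\pi ir}$ and $\theta'$ as smooth coordinates on the resulting closed manifold $Y$. The forms $w\,d\theta'$ and $w\,dr$ are smooth in these coordinates. So is $H\,dr$, because $H$ vanishes to infinite order at $w=0$. Along the circle $\zeta=0$,
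$$
\alpha_1\wedge d\alpha_1=A\Theta\,d\theta'\wedge dw\wedge dr\ne0,
$$
since $dw\wedge dr$ is a constant multiple of the area form in the $\zeta$-plane. The Reeb field on this circle is $A^{-1}\partial_{\theta'}$.

Multiply the Reeb field on $Y_0$ by a positive function so that the return time becomes $1$. Near the boundary we choose the new field to be $\partial_r+X$. The images of the section under the new flow are the pages of an open book on $Y$ with binding $\zeta=0$, and this open book supports $\ker\alpha$. The meridians of the binding are the curves $\theta=\text{const}-\Theta r$, so the monodromy is $f\circ U_{-\Theta}$ up to isotopy relative to the boundary. The lemma now follows from \eqref{eq:mono} and Proposition \ref{Giroux}.
\end{proof}

\subsection{The Bernoulli property}
The binding has zero volume and $f$ is ergodic, so the Reeb flow on $Y$ is ergodic. The return time is bounded, and its mean is $V/A$. Hence the positive exponent of the flow is $A\lambda(f)/V$. By Proposition \ref{KB}, the flow is Bernoulli.

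The form $V^{-1/2}\alpha$ has unit volume, and its Reeb field is $V^{1/2}$ times that of $\alpha$. Its Reeb flow is thus Bernoulli, with positive exponent
$$
\lambda_N(t)=\frac{A\,\lambda(f)}{\sqrt V}.
$$

\subsection{The value of the exponent}
Fix $N$. The exponent $\lambda(f)$ is continuous in $t$ by Proposition \ref{exponent}. The volume $V$ is continuous in $t$ by \eqref{eq:sigma}, \eqref{eq:cocycle} and dominated convergence. So $\lambda_N$ is continuous on $[1,\infty)$.

By Lemma \ref{positive}, $V\ge NA^2$. Hence $\lambda_N(t)\le\lambda(f)$, and this tends to zero as $t\to\infty$, by Statement 3 of Proposition \ref{exponent} and \eqref{eq:area}.

Now let $t=1$. At a point of $W_a\cup W_b$, take a basis of area one along the two sides of $K_1$. In this basis $DT$ has the form
$$
\begin{pmatrix}1&0\\l_b&1\end{pmatrix}\begin{pmatrix}1&l_a\\0&1\end{pmatrix}.
$$
Here $l_a\ge0$ is the shear of $D_a^j$ at the point, and $l_b\ge0$ is the shear of $D_b$ at its image. We set both equal to zero outside the cylinders. By \eqref{eq:Q},
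$$
Q(DTv)\ge(1+2l_al_b)\,Q(v)\quad\text{for }v\in\K.
$$
The middle geodesics of the cylinders intersect, and $D_a^j$ preserves that of $W_a$. So $l_al_b>0$ on a non-empty open set.

The map $G_t$ does not decrease $Q$ on $\K$. We may therefore apply Statement 4 of Proposition \ref{exponent} with
$$
\kappa=\prod_{i=0}^{N-1}(1+2l_al_b)\circ T^i .
$$
Since $T$ preserves the area, we obtain
$$
A\lambda(f)\ge\frac N2\int\log(1+2l_al_b)\,\omega=cN,
$$
where $c>0$ does not depend on $N$. By Lemma \ref{positive}, $V\le CN$. Consequently $\lambda_N(1)\ge c'\sqrt N$ for some $c'>0$.

Given $\lambda>0$, choose $N$ with $\lambda_N(1)>\lambda$, and then $t$ with $\lambda_N(t)=\lambda$. The pull-back of $V^{-1/2}\alpha$ under the contactomorphism of Lemma \ref{binding} is the required contact form. \qed

\end{document}
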